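# The cohomology of the moduli space of curves concentrates near the middle degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harer and Zagier showed that the rational cohomology of $\mathcal M_g$ has dimension at least $(cg)^{2g}$, but their argument does not say in which degrees it lies. We prove that all but a super-exponentially small fraction of it lies in degrees $3g+o(g)$. The same holds with marked points and boundary components, and for Penner's chain complex of filling arc families.

## 1. Introduction

A main purpose of arc complexes is to compute the homology of moduli space. Penner's study of their structure [Pe1, §6] ends with a spectral sequence aimed at this problem. Their best-known output is the Euler characteristic [HZ, Pe3]. Harer and Zagier proved
$$\sum_k(-1)^k\dim H^k(\mathcal M_g;\mathbb Q)\ \sim\ \frac{\zeta(1-2g)}{2-2g}=\pm\, g^{2g}e^{O(g)}. \tag{1.1}$$
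We determine, to leading order, the degrees that carry this cohomology.

### Previous results

* In degrees up to about $2g/3$ the cohomology is stable and has subexponential dimension (Harer stability and its refinements, and Madsen–Weiss [MW]). It vanishes above degree $4g-5$ [Har].
* Chan–Galatius–Payne [CGP] proved that $\dim H^{4g-6}(\mathcal M_g)$ grows at least exponentially. Payne–Willwacher [PW] and Canning–Larson–Payne–Willwacher [CLPW] proved the same for $H^{4g-k}$ for most $k$ between $6$ and $79$. These lower bounds are negligible compared with (1.1).
* Choi–Kiem [CK] study the distribution of the Betti numbers of $\overline{\mathcal M}_{g,n}$ in a different regime, that of many marked points.
* By Gromov [Gr] and McMullen [Mc], the $L^2$-Betti numbers of the mapping class group vanish outside degree $3g-3$. By Lück's theorem [Lü], this controls towers of finite covers for fixed $g$. It says nothing about $\mathcal M_g$ itself.

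To my knowledge, the bulk of the cohomology had not been confined to any window of width $o(g)$. It could, for instance, have been near degree $4g$.

### Results

**Theorem A.** *For all $\varepsilon,A>0$ and all sufficiently large $g$,*
$$\sum_{|k-(3g-3)|\ge\varepsilon g}\dim H^k(\mathcal M_g;\mathbb Q)\ \le\ e^{-Ag}\sum_k\dim H^k(\mathcal M_g;\mathbb Q).$$
*Moreover, there are degrees $k(g)=3g+o(g)$ with $\dim H^{k(g)}(\mathcal M_g;\mathbb Q)=g^{2g}e^{O(g)}$.*

Let $\Gamma$ be the mapping class group of a closed surface of genus $g$. Let $\mathbb H$ be its representation on the first complex cohomology group of the surface.

**Theorem B.** *Fix $\varepsilon,A>0$ and $m\ge0$. For all sufficiently large $g$, every finite-dimensional unitary representation $U$ of $\Gamma$, and every $k$ with $|k-(3g-3)|\ge\varepsilon g$,*
$$\dim H^k(\Gamma;U\otimes\mathbb H^{\otimes m})\le e^{-Ag}g^{2g}\dim U .$$

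By Shapiro's lemma, this applies uniformly to all finite-index subgroups of $\Gamma$.

**Corollary C.** *For fixed $b,s\ge0$, Theorem A holds for the pure mapping class group $\Gamma_{g,b}^s$ of a surface with $b$ boundary components and $s$ punctures. For fixed $b\geq1$, it also holds for the rational homology of Penner's chain complex of filling arc families in the bordered surface $F^0_{g,b}$.*

We do not prove concentration in the single degree $3g-3$.

### Method

Gromov's argument gives a spectral gap away from the middle degree when the Kähler form has a bounded primitive. McMullen constructed such primitives on Teichmüller space, but they are not $\Gamma$-invariant.

The main new step, Proposition 6, averages them to an approximate primitive on large balls in moduli space itself. It rests on two facts:

* a surface with few short loops has few mapping classes of bounded mean distortion (Lemma 4);
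* Brownian motion for unit time produces only bounded mean distortion (Lemma 5).

The remaining surfaces are super-exponentially rare (Lemma 3), and a heat trace estimate finishes the proof. The scheme is inspired by Benjamini–Schramm approximation of Betti numbers [ABB+]. Here, however, the dimension tends to infinity and there is no tower of covers.

**Conventions.** Put $n=3g-3$. The letters $C,c$ denote positive universal constants, which may change from line to line. Other dependence is displayed, as in $C(r)$. No constant depends on $g$.

## 2. Weil–Petersson estimates

Let $\mathcal T$ be Teichmüller space. Tangent vectors at a hyperbolic surface $(X,h)$ are harmonic Beltrami differentials $\mu$, with Weil–Petersson (WP) norm $|\mu|_{WP}^2=\int_X|\mu|^2$. Let $\omega$ be the Kähler form. The operator $G=-2(\Delta_X-2)^{-1}$ has a positive symmetric kernel, and $G1=1$. We use four known facts.

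**(W1)** [Wp1] The sectional curvature is nonpositive. Up to a universal factor,
$$R_{i\bar jk\bar l}=\int_X G(\mu_i\bar\mu_j)\mu_k\bar\mu_l+\int_X G(\mu_i\bar\mu_l)\mu_k\bar\mu_j .$$

**(W2)** [Wf1; Wf2, §3] A neighbourhood of $X$ is parametrized by a smooth family of hyperbolic metrics
$$h_\mu=h+\dot h_\mu+(|\mu|^2+G|\mu|^2)h+O(\mu^3).$$
Here $\dot h_\mu$ is trace-free, depends linearly and pointwise on $\mu$, and has eigenvalues $\pm2|\mu|$. In these coordinates the WP Christoffel symbols vanish at $\mu=0$.

**(W3)** [Wp2, Wf2, Ga] Geodesic length functions satisfy $\operatorname{Hess}\ell_\gamma\ge0$. In a frame tangent to $\gamma$, one has $d\ell_\gamma(\mu)=\int_\gamma\operatorname{Re}\mu$. The gradient $\nu_\gamma$ of $\ell_\gamma$, lifted to the hyperbolic plane, is a sum over the lifts $\tilde\gamma$. The term for $\tilde\gamma$ has pointwise norm $\frac2\pi\operatorname{sech}^2d(\cdot,\tilde\gamma)$, and it equals $\frac2\pi$ along $\tilde\gamma$ in the tangent frame.

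**(W4)** [Mc, Theorem 7.1, with Nehari's bound] There is a continuous $\Gamma$-equivariant family $(\theta_z)_{z\in\mathcal T}$ of real 1-forms on $\mathcal T$ with
$$d\theta_z=\omega,\qquad |\theta_z|_{WP}\le C\sqrt g.$$
Each difference $\theta_z-\theta_{z'}$ is the real part of a holomorphic form.

The forms in (W4) come from the difference between the Fuchsian and quasifuchsian projective structures. That difference has sup norm at most $3/2$, and $X$ has area $4\pi(g-1)$.

For a constant $a>0$, call a simple closed geodesic *short* if its length is at most $4a$. Call a finite family $(\mu_i)$ *Bessel* if $\sum_i\langle\mu_i,\mu\rangle^2\le|\mu|_{WP}^2$ for all $\mu$.

**Lemma 1.** *There is a universal $a\in(0,1/10)$ such that short geodesics have disjoint collars of width $1$, and the following hold whenever $\operatorname{sys}X\ge a$. Sums over curves run over the short ones.*

1. *For a Bessel family, $\rho=\sum|\mu_i|^2$ satisfies $\rho+G\rho+|\nabla^2G\rho|\le C$ on $X$.*
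2. *$\operatorname{Ric}\ge-C$, and the Weitzenböck operator $\mathcal R$ on forms has norm at most $Cg$.*
3. *The nonnegative forms $A_\gamma=d\ell_\gamma\otimes d\ell_\gamma+\operatorname{Hess}\ell_\gamma$ satisfy $\operatorname{tr}A_\gamma\le C$ and $\sum_\gamma A_\gamma\le C$.*
4. *$\sum_\gamma|\nu_\gamma|\le C$ on $X$. Also $\langle\nu_\gamma,\nu_{\gamma'}\rangle=\frac2\pi\ell_\gamma\delta_{\gamma\gamma'}+e_{\gamma\gamma'}$, where $\sum_{\gamma'}|e_{\gamma\gamma'}|\le a/\pi$.*

*Proof.* (4) By the collar lemma, short geodesics have disjoint collars of a width $w(a)$ that tends to infinity as $a\to0$. So at most $Ce^d$ of their lifts come within distance $d$ of a given point, with $C$ independent of $a$. With (W3), this gives the first bound.

Along one lift, the terms from all other lifts sum to at most $Ce^{-w(a)}$. Thus $\sum_{\gamma'}|e_{\gamma\gamma'}|\le Ca\,e^{-w(a)}$, which is at most $a/\pi$ for small $a$. Fix such an $a$ from now on.

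(1) Cauchy's estimates give
$$|\mu(p)|^2+|\nabla\mu(p)|^2\le C\int_{B(p,a/2)}|\mu|^2. \tag{2.1}$$
In particular, the functional $\mathrm{ev}_p:\mu\mapsto\mu(p)$ has norm at most $C$, and $\rho+|\nabla\rho|\le C$. Now use $0\le G\rho\le\sup\rho$ and the interior Schauder estimate for $\Delta G\rho=2(G\rho-\rho)$.

(2) Take $\rho$ for an orthonormal basis. Since $G$ is a contraction on $L^1$ and $L^2$, (W1) gives $-\operatorname{Ric}(\mu,\mu)\le C\sup\rho\,|\mu|^2_{WP}$.

Also by (W1), the curvature tensor is a sum of boundedly many integrals
$$\iint G(p,p')\,\xi_1\otimes\xi_2\otimes\xi_3\otimes\xi_4,$$
where each $\xi_i$ is $\mathrm{ev}_p$, $\mathrm{ev}_{p'}$ or a conjugate of one of them. Each integrand contributes to $\mathcal R$ a product of four exterior or interior multiplications, each of norm at most $C$. Finally, $\iint G=4\pi(g-1)$.

(3) The $h_\mu$-length of the fixed $h$-geodesic bounds $\ell_\gamma$ from above, with equality at $\mu=0$. So (W2) gives
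$$A_\gamma(\mu,\mu)\le C\int_\gamma(|\mu|^2+G|\mu|^2).$$
The trace bound follows from (1).

Let $\sigma$ be arclength measure on the union of the short geodesics. Its lift gives mass at most $Ct$ to each disc of radius $t\le1$. By (2.1), $\int|\mu|^2d\sigma\le C|\mu|_{WP}^2$. On the hyperbolic plane the kernel of $G$ is at most $C(1+|\log d|)e^{-2d}$, so $G\sigma\le C$. Hence $\int G|\mu|^2\,d\sigma\le C|\mu|^2_{WP}$ as well. ∎

## 3. Closing up the thick part

Let $\Omega=\{\operatorname{sys}>3a\}\subset\mathcal M_g$. We embed $\Omega$ in a compact orbifold with Ricci curvature bounded below.

Fix a smooth function $\varphi$ with $0\le\varphi'\le1$, equal to $\ell-a$ for $\ell\le3a/2$ and constant for $\ell\ge2a$. Let $\tilde N$ be the set of tuples $(X,(t_\gamma))$, where $X\in\mathcal T$ and $\gamma$ runs over all essential simple closed curves, such that
$$F_\gamma:=t_\gamma^2-\varphi(\ell_\gamma(X))=0\quad\text{for all }\gamma,$$
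and $t_\gamma>0$ for all but finitely many $\gamma$. Near any point, only the coordinates $t_\gamma$ of short curves vary. So $\tilde N$ is locally cut out of $\mathcal T\times\mathbb R^{\{\text{short curves}\}}$ by the corresponding $F_\gamma$.

By Lemma 1(4), the Gram matrix $M$ of the gradients $\nabla F_\gamma$ is the sum of two matrices. The first is diagonal, with entries $4\varphi+\frac2\pi\ell\varphi'^2\ge2a/\pi$. The second is symmetric, with absolute row sums at most $a/\pi$. Therefore
$$\|M^{-1}\|_{\ell^2\to\ell^2}\le C,\qquad \|M^{-1}\|_{\ell^\infty\to\ell^\infty}\le C. \tag{3.1}$$
In particular, $\tilde N$ is a smooth manifold of dimension $2n$. Give it the induced metric.

The group $(\bigoplus_\gamma\mathbb Z/2)\rtimes\Gamma$ acts properly and isometrically, the first factor by sign changes. The quotient orbifold $N$ has underlying space $\{\operatorname{sys}\ge a\}$, which is compact. Hence $\tilde N$ is complete. The metric of $N$ agrees with the WP metric on $\{\operatorname{sys}>2a\}\supset\Omega$.

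From now on, distances and balls refer to $N$ or $\tilde N$, except on surfaces. Functions on $\mathcal T$ are pulled back to $\tilde N$ without comment.

**Lemma 2.** *We have $\operatorname{Ric}_{\tilde N}\ge-C$. At each point of $\tilde N$ there are a Bessel family $(\mu_i)_{i\geq 1}$ and a vector $\mu_0$ with $\sup_X|\mu_0|\le C$ such that, for smooth $f$ on $\mathcal T$,*
$$|\nabla f|_{\tilde N}^2=\sum_{i\geq1} df(\mu_i)^2,\qquad \Delta_{\tilde N}f=\sum_{i\geq1}\operatorname{Hess}f(\mu_i,\mu_i)+df(\mu_0).$$

*Proof.* Put $H_\gamma=\operatorname{Hess}F_\gamma$. Then $\pm H_\gamma\le C(dt_\gamma^2+A_\gamma)$. By Lemma 1(3), the trace of $H_\gamma$ on any subspace is bounded, and
$$\sum_\gamma|H_\gamma(v,v)|+\sum_\gamma|H_\gamma(v,\cdot)|^2\le C|v|^2.$$

The second fundamental form is $\mathrm{II}=-\sum (M^{-1})_{\gamma\gamma'}H_\gamma\nabla F_{\gamma'}$. By (3.1), $\operatorname{tr}\mathrm{II}=\sum c_\gamma\nabla F_\gamma$ with $|c_\gamma|\le C$. For an orthonormal basis $(e_i)$ of $T\tilde N$, it follows that
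$$|\langle \mathrm{II}(v,v),\operatorname{tr}\mathrm{II}\rangle|+\sum_i|\mathrm{II}(v,e_i)|^2\le C|v|^2 .$$
The ambient sectional curvatures are nonpositive, so their partial trace over the $e_i$ is at least the ambient Ricci curvature. The Gauss equation and Lemma 1(2) give the Ricci bound.

For the formulas, let $\mu_i$ and $\mu_0$ be the projections of $e_i$ and $\operatorname{tr}\mathrm{II}$ to $T\mathcal T$. Lemma 1(4) bounds $\mu_0$. ∎

Let $P_t=e^{t\Delta}$ be the heat semigroup of $\tilde N$, with kernel $p_t$. It also acts on functions on $N$. Since $\dim\tilde N\le6g$ and $\operatorname{Ric}\ge-C$, the following standard estimates hold.

* **(H1)** $P_1f(x)\le e^{C(g+d(x,y)^2)}P_2f(y)$ for bounded $f\ge0$. This is the Li–Yau Harnack inequality [LY].
* **(H2)** $\int|\nabla_yp_1(y,y')|^2/p_1(y,y')\,dy'\le Cg$. To see this, integrate the Li–Yau inequality $|\nabla p|^2/p\le2\partial_tp+Cg\,p$ at $t=1$ and use $P_t1=1$.
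* **(H3)** If $0\le f\le T$, then $|\nabla P_1f|\le C\,P_1f\,\sqrt{\log(T/P_1f)}$. This is Hamilton's dimension-free estimate [Ham, Ko].
* **(H4)** Let $|B_x|$ be the volume of $B(x,\sqrt g)\subset N$. If $S\subset N$ has diameter at most $r\sqrt g$, then $\int_S|B_x|^{-1}dx\le e^{C(r)g}$. This follows from Bishop–Gromov comparison for orbifolds [Bo].

## 4. Two counting lemmas

Call $X$ **$(L,\delta)$-generic** if the set of points with injectivity radius less than $L$ has area at most $\delta g$. If $L\ge2$ and $\operatorname{sys}X\ge a$, such a surface has at most $C\delta g$ short geodesics, since their collars lie in that set.

Give each surface with $\operatorname{sys}\ge a$ a Delaunay triangulation on a maximal $a/10$-separated set. It has at most $Cg$ edges and degrees at most $C$. Its triangles are uniformly bi-Lipschitz to an equilateral triangle.

The first assertion of the next lemma is essentially due to Fletcher–Kahn–Markovic [FKM], whose method we follow.

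**Lemma 3.** *The set $\Omega$ is covered by $e^{Cg}g^{2g}$ sets of diameter at most $\sqrt g$. For all $L,\delta>0$ there is $c'>0$ such that, for large $g$, the points of $\Omega$ that are not $(L,\delta)$-generic are covered by $g^{(2-c')g}$ such sets.*

*Proof.* **Reduction to triangulations.** Surfaces with isomorphic oriented triangulations are at Teichmüller distance at most $C$. A Teichmüller ball of radius $C$ centred in $\Omega$ is covered by $e^{Cg}$ balls of radius $1/20$ [FKM, Theorem 1.5]. Two points of $\Omega$ in one small ball are joined by a Teichmüller geodesic along which $\operatorname{sys}>3ae^{-1/5}>2a$. This geodesic has WP length at most $\sqrt g$. So it suffices to count triangulations.

**Counting.** We claim that at most $e^{Cg}g^{2g-j}$ triangulations contain $j$ disjoint simple edge cycles that are independent in $H_1(X;\mathbb Z/2)$.

Choose a spanning tree containing all but one edge of each cycle. Add the $j$ omitted edges, and then $2g-j$ further edges, to obtain a homology basis. The complement of the resulting graph is connected and has Euler characteristic $1$, so it is a disc.

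Record the plane tree with all remaining half-edges attached. Mark the tree edges lying on the cycles, and mark each half-edge as omitted, further or other. There are $e^{Cg}$ possible records. It remains to pair the half-edges.

* The omitted half-edges are paired by the record itself.
* The further half-edges have at most $(4g)^{2g-j}$ pairings.
* The other half-edges are paired without crossings in the disc, which leaves $e^{Cg}$ choices.

This proves the claim. The case $j=0$ gives the first assertion.

**Non-generic surfaces.** It remains to find $j\ge c(L,\delta)g$ such cycles when $X$ is not generic. Here "bounded" means bounded in terms of $L$ and $\delta$.

Choose $m\ge c(L,\delta)g$ points of injectivity radius less than $L$, separated by a large bounded distance. Near each there is an essential simple edge cycle of bounded length. Since $\operatorname{sys}\ge a$, each cycle lies within bounded distance of its geodesic. If the separation is large enough, the cycles are therefore disjoint and pairwise non-homotopic.

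Suppose they cut $X$ into $m'$ pieces. They then span a subspace of homology of dimension $m-m'+1$, which is at least $m/10$ if $m'\le0.9m$.

Suppose instead that $m'>0.9m$. At most $2m/3$ pieces have three or more boundary circles. So at least $m/5$ pieces have one or two, and these pieces have positive genus. At least half of them contain a bounded number of triangles. Their handles supply $m/10$ independent classes represented by edge cycles of bounded length.

In both cases there are $m/10$ independent simple edge cycles of bounded length. Degrees are bounded, so each cycle meets boundedly many of the others. A fixed proportion of them are therefore disjoint. ∎

Write $|df|$ for the Hilbert–Schmidt norm of the derivative of a map between surfaces.

**Lemma 4.** *There is a universal $C_0$ with the following property. For every $K$ there are $L,\delta>0$ such that, if $X\in\Omega$ is $(L,\delta)$-generic, then at most $e^{C_0g}$ mapping classes contain an area-preserving diffeomorphism $f:X\to X$ for which the mean of $|df|^2$ is at most $K$.*

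The point is that $C_0$ does not depend on $K$.

*Proof.* **A cellular model.** Move each vertex $v$ to an independent uniformly random point $p_v$ within distance $a/100$, and straighten the edges. A point dividing a straightened edge in a given ratio has bounded density, supported near the original edge. So the squared lengths of the $f$-images of the edges have expected sum at most $CKg$. Since $f$ preserves area, the expected number of $v$ with $\operatorname{inj}f(p_v)<L$ is at most $C\delta g$.

Fix a choice satisfying both bounds up to a factor $3$, and homotope the image into the 1-skeleton. We obtain a map $F$ from the 1-skeleton to itself that is homotopic in $X$ to $f$. It sends vertices to vertices and edges to edge paths, and
$$\sum_e|F(e)|^2\le C(K)g,\qquad \#\{v:\operatorname{inj}F(v)<L-1\}\le C\delta g. \tag{4.1}$$
Here $|\cdot|$ counts edges, and it is an upper bound for hyperbolic length.

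**A sparse subgraph.** Let $1\le T<L-1$, and take a maximal $T$-separated set of vertices. At most $Ce^{-T/2}g$ of them have injectivity radius at least $T$, because they are centres of disjoint embedded discs of radius $T/2$. At most $C\delta g$ of them do not.

Joining points at distance at most $2T+3$ gives a connected graph. Realize a spanning tree of it by edge paths of length at most $CT$. The result is a connected subgraph $S$ with at most $CT(e^{-T/2}+\delta)g$ edges.

For each vertex $v$ fix an edge path $\sigma_v$ from $v$ to $S$ of length at most $CT$, trivial if $v\in S$. For an edge $e$ from $v$ to $v'$, put $\pi_e=\sigma_v^{-1}e\,\sigma_{v'}$. None of these choices depends on $f$.

Choose $T=T(K)$ large, and require $\delta\le e^{-T/2}$. By (4.1) and Cauchy–Schwarz, $\sum_{e\subset S}|F(e)|\le g$.

**Encoding.** Each edge occurs at most $C(T)$ times in the paths $\pi_e$. Hence $\sum_e|F(\pi_e)|^2\le C(K)g$. Call $e$ *exceptional* if $|F(\pi_e)|$ is at least the injectivity radius at the initial point of $F(\pi_e)$. There are at most $C(K)(\delta+L^{-2})g$ exceptional edges. For large $L$ and small $\delta$, Cauchy–Schwarz gives
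$$\sum_{e\text{ exceptional}}|F(\pi_e)|\le g.$$

Record the image of one vertex of $S$ and the set of exceptional edges. Record also the lengths and successive steps of the paths $F(e)$ for $e\subset S$, and of $F(\pi_e)$ for exceptional $e$. These are at most $Cg$ paths of total length at most $2g$. So there are at most $e^{C_0g}$ records, with $C_0$ universal.

A record determines $F|_S$, and therefore the endpoints of every $F(\pi_e)$. If $e$ is not exceptional, those endpoints determine the homotopy class of $F(\pi_e)$, because the path lies in the embedded disc about its initial point. Every loop based in $S$ is homotopic to a product of paths $\pi_e^{\pm1}$. So the record determines the outer action of $f$ on $\pi_1X$, and hence its mapping class. ∎

## 5. An approximate primitive on moduli space

For $y,z\in\mathcal T$ and $q>0$, let $E_q(y,z)$ be the infimum of the mean of $|df|^q$ over area-preserving diffeomorphisms $f:y\to z$ compatible with the markings. Such maps exist by Moser's theorem.

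The function $E_q$ is $\Gamma$-invariant and upper semicontinuous. It is symmetric, because a $2\times2$ matrix of determinant $1$ has the same norm as its inverse.

**Lemma 5.** *For $q\ge2$ and $y\in\tilde N$, we have $\int E_q(y,y')\,p_1(y,y')\,dy'\le C(q)$.*

*Proof.* Fix a point of $\tilde N$ lying over $(X,h)$. By (W2), the area density of $h_\mu$ relative to $h$ is
$$1+G|\mu|^2-|\mu|^2+O(\mu^3)=1+\tfrac12\Delta G|\mu|^2+O(\mu^3).$$
Pull $h_\mu$ back by the time-one flow of $-\frac12\nabla G|\mu|^2$. This removes the quadratic term. The total area is constant, so Moser's construction removes the remainder by diffeomorphisms $\mathrm{id}+O(\mu^3)$ depending smoothly on $\mu$.

We obtain a family of metrics that represents the same points of $\mathcal T$ and has constant area form:
$$\tilde h_\mu=h+\dot h_\mu+(|\mu|^2+G|\mu|^2)h-\nabla^2G|\mu|^2+O(\mu^3).$$
The quadratic term is linear in the function $|\mu|^2$. Its sum over a Bessel family is thus $(\rho+G\rho)h-\nabla^2G\rho$, which is bounded by Lemma 1(1).

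For a nonzero tangent vector $v$ to $X$, regard $\psi=\tilde h_\mu(v,v)$ as a function on a neighbourhood in $\tilde N$. By Lemma 2,
$$|\nabla\psi|+|\Delta\psi|\le C\psi$$
at the chosen point. The unit tangent bundle of $X$ is compact, so the same holds with $C+1$ on a neighbourhood independent of $v$.

For each area-preserving $f:y\to X$, the function $|df|^2_{\tilde h_\mu}$ at a point of $y$ is a sum of two such functions $\psi$. So the mean $\Psi_f$ of $|df|_{\tilde h_\mu}^q$ satisfies $|\nabla\Psi_f|+|\Delta\Psi_f|\le C(q)\Psi_f$ on this neighbourhood.

Since the area form is constant, $E_q(y,\cdot)=\inf_f\Psi_f$ there. An infimum of such supersolutions is a locally Lipschitz weak supersolution. Hence $\Delta E_q(y,\cdot)\le C(q)E_q(y,\cdot)$ weakly on all of $\tilde N$.

The parabolic maximum principle on an exhaustion gives $P_1E_q(y,\cdot)\le e^{C(q)}E_q(y,\cdot)$. Evaluate at $y$, where $E_q(y,y)\le2^{q/2}$. ∎

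For a real 2-covector $e$, let $|e|_1$ be the infimum of $\sum|\xi_i||\xi_i'|$ over all expressions $e=\sum\xi_i\wedge\xi_i'$.

**Proposition 6.** *For all $r\ge1$ and $\eta>0$ there are $L,\delta>0$ such that the following holds for large $g$. For every $x\in N$ there is a smooth real 1-form $\theta$ on $\Omega$ with $|\theta|\le C\sqrt g$, such that*
$$|d\theta-\omega|_1\le\eta g$$
*at every $(L,\delta)$-generic $y\in\Omega$ with $d(x,y)\le r\sqrt g$. The constant $C$ is universal.*

*Proof.* **Parameters.** Let $\beta\in(0,1/2)$ be small in terms of $\eta$. Choose $C_1=C_1(r)$ so that the factor in (H1) is at most $\frac12e^{C_1g}$ at distances up to $r\sqrt g$. Choose an integer $R\ge2$ with
$$\beta(R-1)\ge C_0+C_1+2,$$
and put $q=4R+4$. By Lemma 5 there is $K>1$ such that, for every $y$, the event $E_q(y,y')\ge K$ has probability at most $\beta$ under $p_1(y,y')dy'$. Take $L,\delta$ from Lemma 4 for this $K$.

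Let $D(y,z)$ be the least positive integer $j$ with $E_{q/j}(y,z)<K$. This function is symmetric and $\Gamma$-invariant. It satisfies the triangle inequality, by the chain rule, Hölder's inequality and preservation of area. Put
$$\kappa(y,z)=e^{-\beta gD(y,z)}\,\mathbf 1_{D(y,z)\le R}.$$

**The form.** Lift $x$ to $\tilde N$. Let $\pi_0$ be the image in $\mathcal T$ of the probability measure $p_2(x,z)dz$, and let $\pi=\sum_{\phi\in\Gamma}\phi_*\pi_0$. For $y'\in\tilde N$ define a probability measure on $\mathcal T$ by
$$m_{y'}=\frac{\kappa(y',\cdot)\,\pi}{Z(y')},\qquad Z(y')=\int\kappa(y',\cdot)\,d\pi .$$
If $Z(y')$ is $0$ or $\infty$, use instead the point mass at the image of $y'$. For $y\in\tilde N$ lying over $\Omega$, set
$$\theta(y)=\int p_1(y,y')\int\theta_z(y)\,dm_{y'}(z)\,dy' .$$

This form is invariant, so it descends to $\Omega$. By (W4), $|\theta|\le C\sqrt g$. By (W4) and Cauchy's estimates, the derivatives of $\theta_z$ are locally bounded, uniformly in $z$. So $\theta$ is smooth, and
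$$(d\theta-\omega)(y)=\int d_yp_1(y,y')\wedge\Big(\int\theta_z(y)\,dm_{y'}(z)\Big)dy'. \tag{5.1}$$

**The measures vary slowly.** Fix a generic $y$ over $\Omega$ with $d(x,y)\le r\sqrt g$. Let $U_j=\{z\in\mathcal T:D(y,z)\le j\}$. We claim that
$$\pi(U_1)\ge e^{-C_1g},\qquad \pi(U_{R+1})\le e^{C_0g}. \tag{5.2}$$
The first bound follows from (H1), since $P_1\mathbf 1_{U_1}(y)\ge1/2$.

For the second, suppose $\phi z$ and $\phi'z$ both lie in $U_{R+1}$. Then $D(y,\phi\phi'^{-1}y)\le2R+2$, so $E_2(y,\phi\phi'^{-1}y)<K$. By Lemma 4, for each $z$ at most $e^{C_0g}$ elements $\phi$ satisfy $\phi z\in U_{R+1}$. Integrating against $\pi_0$ proves (5.2).

If $y'$ lies over $U_1$, let $m'_{y'}$ be the restriction of $m_{y'}$ to $U_{R-1}$. Otherwise let $m'_{y'}=0$.

Suppose $y'$ lies over $U_1$. Then $\kappa(y',\cdot)$ vanishes outside $U_{R+1}$ and is at least $e^{-g}$ on $U_1$. By (5.2), $e^{-(C_1+1)g}\le Z(y')<\infty$. Outside $U_{R-1}$ we have $\kappa(y',\cdot)\le e^{-\beta(R-1)g}$. By the choice of $R$, the measure $m_{y'}-m'_{y'}$ has mass at most $e^{-g}$.

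On $U_{R-1}$, the ratio $\kappa(y',\cdot)/\kappa(y,\cdot)$ lies between $e^{-\beta g}$ and $e^{\beta g}$. Let $m_*$ be the probability measure on $U_{R-1}$ proportional to $\kappa(y,\cdot)\pi$. Then, for all $y'$,
$$dm'_{y'}(z)=f_z(y')\,dm_*(z),\qquad 0\le f_z\le e^{2\beta g}.$$

**Estimating (5.1).** The mass of $m_{y'}-m'_{y'}$ is at most $1$, and its mean under $p_1(y,y')dy'$ is at most $\beta+e^{-g}$. By Cauchy–Schwarz and (H2), this part contributes at most $Cg\sqrt{\beta+e^{-g}}$ to the norm of (5.1).

The contribution of $m'_{y'}$ is $\int d(P_1f_z)(y)\wedge\theta_z(y)\,dm_*(z)$. Write $P(z)=P_1f_z(y)$, so that $\int P\,dm_*\le1$. By (H3), Cauchy–Schwarz and the inequality $-P\log P\le1$,
$$\int|\nabla P_1f_z(y)|\,dm_*\le C\Big(\int P\,(2\beta g-\log P)\,dm_*\Big)^{1/2}\le C\sqrt{2\beta g+1}.$$
Altogether, $|d\theta-\omega|_1\le C\sqrt\beta\,g$ at $y$ for large $g$. Choose $\beta$ with $C\sqrt\beta\le\eta$. ∎

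## 6. The Witten Laplacian

Fix $m$. Let $V$ be the flat bundle associated with $U\otimes\mathbb H^{\otimes m}$, using the Hodge metric on $\mathbb H$. Write its flat connection as $\nabla+\Theta$, with $\nabla$ unitary and $\Theta$ self-adjoint.

Over $\Omega$, the operator $\Theta\wedge$ on $V$-valued forms has norm at most $B=Cm$. It is enough to check this for $\mathbb H$. The squared Hodge norm is a minimal energy, so its derivative may be computed with the harmonic representative held fixed. Thus $\Theta(\mu)$ is a universal multiple of the compression, to harmonic 1-forms, of pointwise multiplication by $\dot h_\mu$.

Consequently $\Theta\wedge$ is a compression of a multiplication operator on $L^2(X;T^*X)\otimes\Lambda^\bullet T_X^*\mathcal T$. At $p\in X$, that operator is a sum of two bounded matrices tensored with $\operatorname{Re}\mathrm{ev}_p\wedge$ and $\operatorname{Im}\mathrm{ev}_p\wedge$. It is bounded by (2.1).

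From now on assume $g\ge B^2$.

### The operator

Choose a smooth function $w\ge0$ on $(3a,\infty)$ that equals $1/(\ell-3a)$ near $3a$ and vanishes for $\ell\ge4a$. Put $W=\sum_\gamma w(\ell_\gamma)$ on $\Omega$. Following Witten, define
$$d_\pm=d_\nabla\pm dW\wedge,\qquad Q_\pm(u)=\|d_\pm u\|^2+\|d_\pm^*u\|^2,\qquad Q=Q_+ .$$
Here $\|\cdot\|$ is the $L^2$ norm on $V$-valued forms on $\Omega$.

For compactly supported Lipschitz $u$, the Weitzenböck formula reads
$$Q_\pm(u)=\|\nabla u\|^2+\int|\nabla W|^2|u|^2+\int\langle(\mathcal R+\mathcal F\pm\mathcal W)u,u\rangle. \tag{6.1}$$
The term $\mathcal F$ comes from the curvature $-\Theta\wedge\Theta$ of $\nabla$. Up to sign, it equals
$$(\Theta\wedge)(\Theta\wedge)^*+(\Theta\wedge)^*(\Theta\wedge)-\sum_i\Theta(e_i)^2.$$
The last sum is $(\Theta\wedge)^*(\Theta\wedge)$ on 0-forms, so $|\mathcal F|\le3B^2$. The norm of $\mathcal W$ is at most the trace norm of $\operatorname{Hess}W$.

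By Lemma 1(3) and (4),
$$|\nabla W|^2\ge c\sum_\gamma w'(\ell_\gamma)^2,\qquad |\mathcal W|\le C\sum_\gamma\big(|w'|+|w''|\big)(\ell_\gamma).$$
Near $3a$ we have $|w'|+|w''|=o(w'^2)$. So, for every $\eta>0$,
$$|\mathcal W|\le\eta|\nabla W|^2+C(\eta)\cdot\#\{\text{short geodesics}\}. \tag{6.2}$$
There are at most $n$ short geodesics. Hence the total zeroth-order term in (6.1) is at least $\frac12|\nabla W|^2-Cg$, and
$$\tfrac12\int|\nabla W|^2|u|^2\le Q(u)+Cg\|u\|^2. \tag{6.3}$$

Let $H\ge0$ be the operator on $k$-forms associated with the closure of $Q$ on compactly supported forms.

**Lemma 7.** *For $\tau>0$, we have $\dim H^k(\Gamma;V)\le e^{8\tau B^2}\operatorname{Tr}e^{-2\tau H}$.*

*Proof.* The lengths of the short curves are part of a Fenchel–Nielsen coordinate system. A partition of unity therefore gives a vector field on $\mathcal M_g$ along which every short length increases at unit speed. Its flow pushes every compact set into $\Omega$. Thus every cycle is homologous to one in $\Omega$, and $H^k(\Gamma;V)$ injects into $H^k(\Omega;V)$.

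Put $d'=d_++\Theta\wedge$. This is the flat differential conjugated by $e^{-W}$. For a closed smooth form $\xi$ on $\mathcal M_g$, the form $e^{-W}\xi$ lies in $L^2(\Omega)$. Let $u$ be its projection to the orthogonal complement of $d'C_c^\infty$. Then $d'u=d'^*u=0$, so $u$ is smooth.

If $u=0$, then $\xi|_\Omega$ is an $L^2_{\rm loc}$ limit of exact forms, and so is exact by Poincaré duality. Hence the space of $L^2$ solutions of $d'u=d'^*u=0$ has dimension at least $\dim H^k(\Gamma;V)$.

For such a solution $u$ and a compactly supported Lipschitz function $\chi$,
$$Q(\chi u)\le2\int|\nabla\chi|^2|u|^2+4B^2\|\chi u\|^2. \tag{6.4}$$
The function $\sigma=\min(\operatorname{sys}-3a,a)$ is Lipschitz, and $|\nabla W|^2\ge c\sigma^{-4}-C$. Apply (6.3) and (6.4) with $\chi=(\sigma-t)_+$, and let $t\to0$. This gives $\int\sigma^{-2}|u|^2<\infty$.

For $\chi_t=\min(1,(\sigma/t-1)_+)$, it follows that $\int|\nabla\chi_t|^2|u|^2\to0$. By (6.4) and lower semicontinuity, $u$ lies in the form domain of $H$ and $Q(u)\le4B^2\|u\|^2$. Jensen's inequality gives $\langle e^{-2\tau H}u,u\rangle\ge e^{-8\tau B^2}\|u\|^2$. Sum over an orthonormal family of solutions. ∎

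**Lemma 8.** *For $v\in L^2$ and $x\in\Omega$,*
$$|e^{-H}v(x)|^2\le\frac{e^{Cg}}{|B_x|}\int e^{-2\sqrt g\,d(x,\cdot)}|v|^2 .$$

*Proof.* Extend $|v|$ by zero to $N$. The potential in (6.1) is at least $-Cg$. Kato's semigroup domination [HSU] and domain monotonicity of Dirichlet heat kernels give $|e^{-H}v|\le e^{Cg}P_1|v|$.

By (H1), $P_1|v|(x)\le e^{Cg}P_2|v|(y)$ for $y\in B(x,\sqrt g)$. Square and average over this ball. Then use Davies' inequality
$$\|e^{-\psi}P_2f\|\le e^{2g}\|e^{-\psi}f\|,\qquad \psi=\sqrt g\,d(x,\cdot).$$
It follows by differentiating $\|e^{-\psi}P_tf\|^2$ and using $|\nabla\psi|^2\le g$. Since $\psi\le g$ on the ball, the lemma follows. ∎

The next lemma is Gromov's argument [Gr], with error terms.

**Lemma 9.** *For $\varepsilon\in(0,1]$ there is $\lambda\in(0,1]$ such that, for every $r\ge1$, there are $L,\delta>0$ with the following property for large $g$. Suppose that $|k-n|\ge\varepsilon g$, and that every point of $\Omega\cap\bar B(x,r\sqrt g)$ is $(L,\delta)$-generic. Then*
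$$Q(u)\ge\lambda g\|u\|^2$$
*for every Lipschitz $k$-form $u$ with compact support in that set.*

*Proof.* Let $\eta\in(0,1/4)$, and take $L,\delta,\theta$ from Proposition 6. Increase $L$ and decrease $\delta$ so that the last term of (6.2) is at most $\eta g$ at generic points.

Let $\Lambda$ be the adjoint of $\omega\wedge$, so that $[\Lambda,\omega\wedge]=n-k$ on $k$-forms. For a real covector $\xi$, the operator $[\Lambda,\xi\wedge]$ is interior multiplication by a vector of length $|\xi|$. Consequently $|[\Lambda,e\wedge]|\le2|e|_1$ for every 2-covector $e$. Taking $e=d\theta-\omega$ gives
$$(\varepsilon-2\eta)g\|u\|^2\le|\langle[\Lambda,d\theta\wedge]u,u\rangle|. \tag{6.5}$$

Write $\theta$ also for exterior multiplication by $\theta$. Put $S=[\Lambda,d_+]$ and $\iota=[\Lambda,\theta]$. Since $d\theta\wedge=d_+\theta+\theta d_+$,
$$[\Lambda,d\theta\wedge]=S\theta+\theta S+d_+\iota+\iota d_+ .$$
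Let $I$ act on forms of type $(p,q)$ by $i^{p-q}$. The Kähler identity $[\Lambda,d_\nabla]=-(I^{-1}d_\nabla I)^*$, conjugated by $e^{-W}$, gives $S=-(I^{-1}d_-I)^*$. Therefore $\|Su\|^2+\|S^*u\|^2=Q_-(Iu)$. So the right side of (6.5) is at most
$$C\sqrt g\,\|u\|\,\big(Q(u)+Q_-(Iu)\big)^{1/2}.$$

The isometry $I$ commutes with $\nabla$ and $\mathcal R$. By (6.1)–(6.3), for large $g$,
$$Q_-(Iu)\le Q(u)+\int(2|\mathcal W|+6B^2)|u|^2\le2Q(u)+C\eta g\|u\|^2.$$
Hence
$$(\varepsilon-2\eta)^2g\|u\|^2\le CQ(u)+C\eta g\|u\|^2$$
whenever $2\eta<\varepsilon$. Take $\eta$ to be a small universal multiple of $\varepsilon^2$. This gives $\lambda=c\varepsilon^2$, which is independent of $r$. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** We may assume $\varepsilon\le1$. Take $\lambda$ from Lemma 9. Let $r\ge1$, to be chosen below, and take the corresponding $L,\delta$. Call $x\in\Omega$ *good* if every point of $\Omega\cap\bar B(x,r\sqrt g)$ is $(L,\delta)$-generic.

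Let $x$ be good, let $\|u\|=1$, and put $u_t=e^{-tH}u$. Set
$$\alpha=\tfrac12\sqrt{\lambda g},\qquad \chi=\big(e^{\alpha(r\sqrt g-d(x,\cdot))}-1\big)_+,\qquad Y(t)=\|\chi u_t\|^2 .$$
Then $|\nabla\chi|\le\alpha(\chi+1)$. By approximation in the form domain, Lemma 9 applies to $\chi u_t$. The localization identity for $Q$ gives the Agmon-type estimate
$$Y'=-2Q(\chi u_t)+2\int|\nabla\chi|^2|u_t|^2\le-8\alpha^2Y+4\alpha^2(Y+1)=-4\alpha^2(Y-1).$$
Since $Y(0)\le e^{2\alpha r\sqrt g}$, we get $Y(t)\le2$ at time $t=r/\sqrt\lambda$. Thus $\|(\chi+1)u_t\|\le3$. As $\alpha\le\sqrt g$,
$$\int e^{-2\sqrt g\,d(x,\cdot)}|u_t|^2\le9e^{-r\sqrt\lambda\,g}.$$

Put $\tau=t+1$. Lemma 8 now gives
$$\sup_{\|u\|=1}|e^{-\tau H}u(x)|^2\le\frac{e^{Cg}}{|B_x|}\times\begin{cases}e^{-r\sqrt\lambda\, g}&\text{if $x$ is good,}\\ 1&\text{for every }x\in\Omega.\end{cases} \tag{7.1}$$
The trace of $e^{-2\tau H}$ is the squared Hilbert–Schmidt norm of $e^{-\tau H}$. It is at most the integral of the left side of (7.1) times the rank of the bundle of $V$-valued $k$-forms. That rank is at most $4^n(2g)^m\dim U\le e^{Cg}\dim U$ for large $g$.

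By Lemma 3 and (H4), $\int_\Omega|B_x|^{-1}dx\le e^{Cg}g^{2g}$. Again by Lemma 3, the points that are not good are covered by $g^{(2-c')g}$ sets of diameter at most $(2r+1)\sqrt g$. Applying (H4) to these sets and using Lemma 7, we obtain
$$\frac{\dim H^k(\Gamma;V)}{\dim U}\le e^{8\tau B^2}\Big(e^{(C-r\sqrt\lambda)g}\,g^{2g}+e^{C(r)g}\,g^{(2-c')g}\Big).$$
The constant $C$ is universal. Choose $r$ with $r\sqrt\lambda\ge C+A+1$. Then $\tau$, $C(r)$ and $c'>0$ are independent of $g$, so the right side is at most $e^{-Ag}g^{2g}$ for large $g$. ∎

The second case of (7.1) uses no spectral gap, and it holds with $\tau=1$ in every degree. For fixed $m$ and large $g$, it therefore gives
$$\sum_k\dim H^k(\Gamma;\mathbb H^{\otimes m})\le e^{Cg}g^{2g}. \tag{7.2}$$

**Proof of Theorem A.** By (1.1) and (7.2), the total Betti number of $\mathcal M_g$ is $g^{2g}e^{O(g)}$. There are fewer than $6g$ degrees. Theorem B, with trivial coefficients and a larger $A$, gives the inequality.

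Let $k(g)$ be a degree with the largest Betti number. That Betti number is $g^{2g}e^{O(g)}$, and the inequality forces $k(g)=3g+o(g)$. ∎

**Proof of Corollary C.** We first prove the upper bounds. Gysin sequences reduce $\Gamma^s_{g,b}$ to $\mathcal M_{g,j}$, where $j=b+s$. The $j$-th fibre power of the universal curve is stratified by $\mathcal M_{g,j}$ and copies of $\mathcal M_{g,i}$ with $i<j$. Its Leray spectral sequence over $\mathcal M_g$ involves only the coefficients $\mathbb H^{\otimes m}$ with $m\le j$.

Induct on $j$, using the long exact sequences with compact supports and Poincaré duality. This bounds $\dim H^k(\Gamma^s_{g,b};\mathbb Q)$ by a sum of boundedly many terms $\dim H^{k'}(\Gamma;\mathbb H^{\otimes m})$, with $m$ and $|k-k'|$ bounded in terms of $j$. So the bounds of Theorem B and (7.2) carry over to $\Gamma^s_{g,b}$.

It remains to bound the total Betti number, which we denote by $t(\cdot)$, from below.

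* Integration along the fibre gives $t(\mathcal M_{g,1})\ge t(\mathcal M_g)$.
* On $\mathcal M_{g,1}$, the $3g$-th power of the Euler class at the marked point vanishes. The cokernel of multiplication by this class therefore has dimension at least $t(\mathcal M_{g,1})/3g$. By the Gysin sequence, $t(\Gamma^0_{g,1})\ge t(\mathcal M_g)/3g$.
* For $b\ge1$, the group $\Gamma^0_{g,1}$ is a retract of $\Gamma^s_{g,b}$.
* For $b=0$ and $s\geq1$, the Gysin sequence gives $2t(\Gamma^s_{g,0})\ge t(\Gamma^{s-1}_{g,1})$.

Thus $t(\Gamma^s_{g,b})=g^{2g}e^{O(g)}$, and the proof of Theorem A applies.

Finally, by [Pe2] (see [Pe1, §6]), the chain complex of filling arc families computes the Borel–Moore homology of the moduli space of $F^0_{g,b}$ modulo scaling. This is an oriented manifold of dimension $6g-7+4b$ and a classifying space for $\Gamma^0_{g,b}$. By Poincaré duality, the homology of the complex in degree $p$ is $H^{6g-7+4b-p}(\Gamma^0_{g,b};\mathbb Q)$. The last assertion follows. ∎
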